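\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\de}{\backslash}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{On testing for matroid minors and vertex-minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An element of a matroid is called {\it flexible} for a minor $N$ if it can be deleted, and can also be contracted, without losing $N$. We prove that over a finite field every large well-linked set contains a flexible element, and we prove the same for vertex-minors of graphs. From this we obtain polynomial-time algorithms that test for a fixed minor in a matroid represented over a fixed finite field, and for a fixed vertex-minor in a graph. The first result was conjectured, and later announced, by Geelen, Gerards, and Whittle. The second answers a question that Oum asked in 2005. No grid theorem or structure theorem is used.
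\end{abstract}

\section{Introduction}

Let $N$ be a minor of a matroid $M$. An element $e\notin E(N)$ is called {\it flexible} if $N$ is a minor of both $M\de e$ and $M/e$. Fragile matroids have no such elements. Recall that $M$ is {\it $\cal S$-fragile} if it has a minor in $\cal S$ but, for each $e$, one of $M\de e$ and $M/e$ has none. Early examples are the almost-planar graphs, for which $\mathcal S=\{K_5,K_{3,3}\}$. Gubser \cite{gubser} described these graphs, and Ding, Fallon, and Marshall \cite{dfm} gave a short proof of his theorem.

Such descriptions are known for only a few sets $\cal S$. In this paper we show where flexible elements must occur when the minor is arbitrary, and we use them to decide whether the minor is present. The method also applies to vertex-minors. A {\it local complementation} replaces the subgraph induced on the neighbors of a vertex by its complement. Two graphs are {\it locally equivalent} if they differ by local complementations, and a {\it vertex-minor} of $G$ is an induced subgraph of a graph locally equivalent to $G$.

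\begin{theorem}\label{thm:main}
(i) For every finite field $\F$ and every matroid $N$, there is a polynomial-time algorithm that decides whether the matroid of a given matrix over $\F$ has a minor isomorphic to $N$.\\
\indent (ii) For every graph $H$, there is a polynomial-time algorithm that decides whether a given graph has a vertex-minor isomorphic to $H$.
\end{theorem}

For graph minors the corresponding result is due to Robertson and Seymour \cite{gm13}. Part (i) is the Minor-Recognition Conjecture of Geelen, Gerards, and Whittle \cite{ggw}. They announced a solution as part of their matroid minors project \cite{rota}, but to our knowledge no proof has appeared. Part (ii) answers a question of Oum; see \cite[Section 2]{tour}. Both parts were known for inputs of bounded branch-width or rank-width \cite{co,hlineny}. Recently Barabash, Geelen, McCarty, McFarland, and Wollan \cite{tour} solved a version of (ii) for circle graphs with boundedly many apex vertices.

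To state the theorem behind the algorithms, let $\lambda(X)=r(X)+r(E-X)-r(E)$ for a matroid. For a graph, let $\lambda(X)$ be the rank over $GF(2)$ of the adjacency matrix between $X$ and its complement. A set $W$ is {\it well-linked} if $\lambda(X)\ge\min\{|W\cap X|,|W-X|\}$ for all $X$.

\begin{theorem}\label{thm:flex}
For every finite field $\F$ and integer $k$ there is an integer $\ell$ with the following properties.\\
\indent (i) If $N$ is a $k$-element minor of an $\F$-representable matroid, then every well-linked set of $\ell$ elements outside $N$ contains a flexible element.\\
\indent (ii) If $H$ is a $k$-vertex vertex-minor of a graph $G$, then every well-linked set of $\ell$ vertices outside $H$ contains a vertex $v$ such that $H$ is a vertex-minor of $G'-v$ for every $G'$ locally equivalent to $G$.
\end{theorem}

Large branch-width or rank-width forces a large well-linked set \cite{os}. So we also obtain the irrelevant vertex conjecture for vertex-minors \cite[Conjecture 5]{tour}.

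\begin{corollary}
For every graph $H$ there is an integer $c$ such that every graph $G$ of rank-width at least $c$ has a vertex $v$ with the following property. If $G$ has a vertex-minor isomorphic to $H$, then so does $G'-v$ for every $G'$ locally equivalent to $G$.
\end{corollary}

In the same way, $\cal S$-fragile matroids over $\F$ have bounded branch-width for every finite $\cal S$, as conjectured in \cite{ggw,mwz}. By Theorem \ref{thm:main} they can be recognized in polynomial time. For graphs, statements of this type come from the unique linkage theorem \cite{gm21}, which we do not assume.

Our proof uses Ramsey's theorem to turn a large set of inflexible elements into a periodic matrix, and then to make this matrix highly connected. The main work, in Section \ref{sec:paths}, is to show that such a matrix contains the minor in a second way. That section is needed only for matroids.

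Several tools are borrowed. Our alphabets are a linear version of the letter graphs of Petkov\v sek \cite{letter}. We increase connectivity with blocking sequences \cite{ggk}. The narrowing of bands in Lemma \ref{lem:band} is modeled on the rerouting of curves in surfaces, as in \cite{ghr}. The compression in Lemma \ref{lem:compress} follows Lokshtanov, Ramanujan, Saurabh, and Zehavi \cite{lrsz}.

Three limitations should be noted. The algorithms are deterministic, but their exponents depend on $N$ or $H$. We give no explicit value of $\ell$, and each algorithm contains a finite table that we show to exist but do not compute. Finally, pivot-minors of nonbipartite graphs are not covered.

\section{A few lemmas}

Fix a finite field $\F$ and an integer $k$. We write $A[X,Y]$ and $A[X]=A[X,X]$ for submatrices. Entries are written $A(x,y)$, and this notation is extended linearly to formal combinations of indices. A square matrix is also viewed as a digraph, with an arc $x\to y$ when its $(x,y)$-entry is nonzero. Loops count as cycles.

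A {\it system} on a finite set $V$ is a subspace $L$ of $(\F^2)^V$ of one of the following two kinds.

(M) $L=U\times U^\perp$ for a subspace $U$ of $\F^V$. The {\it states} of an element are the two axes of its plane $\F^2$.

(G) $\F=GF(2)$ and $L$ is an isotropic system \cite{bouchet}. That is, $L$ has dimension $|V|$ and is self-orthogonal under the standard symplectic form. The {\it states} of an element are the three lines through the origin of its plane.

To {\it remove} $v$ in a state $\sigma$, we keep the vectors of $L$ whose $v$-coordinate lies in $\sigma$ and then erase that coordinate. A {\it minor} is the result of a sequence of removals. In case (M) the two removals are deletion and contraction in the matroid represented by $U$.

A matrix $A$ with $A^{\mathsf T}=-A$ {\it represents} $L$ if $L=\{(\mu,A\mu):\mu\in\F^V\}$ after a change of coordinates in each plane that permutes its states. These coordinates are part of the representation. We call the state $\mu_v=0$ {\it off} and the state $(A\mu)_v=0$ {\it on}. Removing elements in the off state gives a principal submatrix. If $A[S]$ is nonsingular, removing $S$ in the on state gives the Schur complement $A/S$.

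In case (M) the matrix is bipartite, and its two sides are a basis and its complement. We call their elements {\it moves} and {\it tests}. Exchanging the two names corresponds to duality. In case (G), changing the entry $A(v,v)$ only exchanges the on state with the third state. A graph defines a system through its adjacency matrix, and its vertex-minors are the graphs that represent minors of this system \cite{bouchet}.

In both cases $\lambda(X)=\rk A[X,V-X]$ is independent of the representation. It is symmetric and submodular. The following facts are standard; see \cite{oxley} for (M) and \cite{bouchet,oum} for (G). Part (iii) is the Bixby--Coullard inequality.

\begin{lemma}\label{lem:std}
(i) Every representation of a minor of $L$ is a principal submatrix of a representation of $L$.\\
\indent (ii) If $\lambda_\sigma$ refers to the removal of $v$ in state $\sigma$, then $\lambda_\sigma(X-v)\le\lambda(X)\le\lambda_\sigma(X-v)+1$.\\
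\indent (iii) If $\sigma\ne\sigma'$ and $X,X'\subseteq V-v$, then $\lambda_\sigma(X)+\lambda_{\sigma'}(X')\ge\lambda(X\cap X')+\lambda(X\cup X'\cup\{v\})-1$.
\end{lemma}

If $A[I,J]$ is nonsingular, let $D=A-A[V,J]\,A[I,J]^{-1}A[I,V]$. Then for $X\supseteq I$ and $X'\supseteq J$,
\begin{equation}\label{eq:D}
\rk A[X,X']=|I|\quad\text{if and only if}\quad D[X,X']=0.
\end{equation}

An {\it instance} consists of a system $L$ on $V$ and a system $L_0$ on a $k$-element set $T\subseteq V$. It is {\it positive} if $L_0$ is a minor of $L$. An element of $V-T$ is {\it flexible} if its removal in each state leaves a positive instance. For a matrix $A$ on $V$, a set $S\subseteq V-T$ is {\it neutral} if removing $S$ in the on state, and the rest of $V-T$ in the off state, gives the system of $A[T]$.

Let $K\supseteq T$, and let $Z^1,\dots,Z^n$ be disjoint copies of a finite set $Z$. A matrix on $K\cup Z^1\cup\dots\cup Z^n$ is {\it periodic} if $A[Z^i,K]$, $A[Z^i]$, and $A[Z^i,Z^j]$ for $i<j$ do not depend on $i,j$. These three matrices and $A[K]$ form its {\it template}. We put
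\[
P=A[Z^i,Z^j]\ \ (i<j),\qquad B=A[Z^i]-P,\qquad \Gamma=P+P^{\mathsf T}=-(B+B^{\mathsf T}).
\]
Given enough lists of elements, all containing $T$ and of bounded length, Ramsey's theorem selects $n$ of them that form a periodic matrix in their given order. The positions where the selected lists agree form $K$.

A template is {\it full} if the columns of $P$ and of $-P^{\mathsf T}$ occur in $A[Z,K]$. We can make a template full by moving the first and last periods into $K$.

\begin{lemma}\label{lem:cycle}
(i) Every element on a cycle of $B$ lies in a set $S\subseteq Z$ with $B[S]$ nonsingular.\\
\indent (ii) Let $B[S]$ be nonsingular and let $m=|\F|\cdot|GL_{|S|}(\F)|$. Let $S^*$ consist of the copies of $S$ in a block of $m$ consecutive periods. Then $A[S^*]$ is nonsingular, and $A/S^*$ agrees with $A$ outside the block. In particular, $S^*$ is neutral.\\
\indent (iii) Do this in successive blocks, keeping from each block only the first copy of $Z-S$. The result is periodic, and its template satisfies
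\[
A'(z,K)=A(z',K),\qquad P'(z,y)=P(z',y'),\qquad B'(z,y)=B(z',y),
\]
where $z'$ is the unique vector in $z+\F^S$ with $B(z',S)=0$.
\end{lemma}

\begin{proof}
(i) Let $Q$ be a diagonal matrix of indeterminates. If all principal minors through $z$ vanish, then $\det(I-QB)$ does not depend on $Q(z,z)$. Taking the logarithmic derivative shows that $\sum_{j\ge0}B(QB)^j$ has $(z,z)$-entry zero. But a shortest cycle through $z$ is the only closed walk from $z$ with its multiset of vertices, so its monomial does not cancel.

(ii) Let a vector $\mu$ have parts $\mu^1,\dots,\mu^m$ in the block, and let $u$ be their sum. On the $i$th period of the block,
\begin{equation}\label{eq:period}
A\mu=\phi^i+B\mu^i,\qquad\text{where}\quad\phi^i=o+Pu-\Gamma\sum_{j<i}\mu^j.
\end{equation}
Here $o$ is the contribution from outside the block, which is independent of $i$. Suppose each $\mu^i$ is supported on $S$ and $A\mu$ vanishes on $S^*$. On $S$ we then have $\mu^i=-B[S]^{-1}\phi^i$ and $\phi^{i+1}=g\phi^i$, where $g=-B[S]^{\mathsf T}B[S]^{-1}$ is invertible. The choice of $m$ gives $\sum_{i=0}^{m-1}g^i=0$, so $u=0$. If $o=0$, it follows that every $\mu^i$ is zero, so $A[S^*]$ is nonsingular. Rows outside the block depend on the $\mu^i$ only through $u$, which proves (ii).

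(iii) Now let $\mu^1$ be arbitrary, with the other assumptions unchanged. By (\ref{eq:period}), the entry of $A\mu$ at the first copy of $z$ is $\phi^1(z')+B(z',\mu^1)$. If $\mu^1$ is supported on $S$, this is $o(z')$. So the new row of $z$ outside the block is the old row of $z'$. Applying this to one block at a time gives the first two formulas.

Next let $\mu$ agree outside $S^*$ with the unit vector at the first copy of $y$. The new $(z,y)$-entry is $P(z',u)+B(z',y)$. Here $P(z',u)$ is the new entry between an earlier copy of $z'$ and $y$, which we have just seen to be $P(z',y')$. This gives the third formula.
\end{proof}

An {\it alphabet} is a set $\Omega$ of {\it letters}, possibly infinite, together with a matrix $A[K]$ on a set $K\supseteq T$, rows $A(a,K)$ for $a\in\Omega$, and a function $P:\Omega^2\to\F$. In case (M) the letters are moves or tests and all data are bipartite. A word $a_1\dots a_n$ defines a matrix on $K\cup\{1,\dots,n\}$ whose $(i,j)$-entry is $P(a_i,a_j)$ for $i\le j$. The alphabet is {\it rigid} if no nonempty word, together with a finite subset of $K-T$, is neutral.

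Again put $\Gamma=P+P^{\mathsf T}$. Two letters $a,b$ are {\it adjacent} if $\Gamma(a,b)\ne0$. They are {\it alike} if they have the same row on $K$ and the same row and column in $P$. We will often use the following observation.
\begin{equation}\label{eq:aba}
\text{\it Replacing $a$ by $aa$, or by $aba$ with $b$ adjacent to $a$, does not affect neutrality.}
\end{equation}
Indeed, in $aa$ the two copies have equal rows. In $aba$ their equations differ by $\Gamma(a,b)\mu_b$, so $\mu_b=0$. The equation at $b$ can then be met by dividing $\mu_a$ between the two copies.

A template in which $B$ has zero diagonal is an alphabet, whose words are obtained by taking one element from each period. Conversely, any word can be used as a period. In that case $B(z,y)=-\Gamma(z,y)$ if $y$ precedes $z$, and $B(z,y)=0$ otherwise.

We need one more use of Ramsey's theorem. Suppose we have many elements $b_1,b_2,\dots$ and, for $i<j$, a third element $v_{ij}$ with $A(b_i,v_{ij})\ne A(b_j,v_{ij})$. We may assume that $A(b_h,v_{ij})$ depends only on the relative order of $h,i,j$. In the triples $(b,b',v)=(b_{2t},b_{2t+1},v_{2t,2t+1})$, each $v$ distinguishes its own pair and no other. So these elements $v$ are distinct, and a periodic matrix with one such triple in each period has
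\begin{equation}\label{eq:split}
B(b,v)\ne B(b',v)\qquad\text{and}\qquad B(v,b)\ne B(v,b').
\end{equation}

\begin{lemma}\label{lem:degree}
There is an integer $\Delta=\Delta(\F,k)$ such that, in a rigid alphabet, any $\Delta$ neighbors of a letter include two that are alike.
\end{lemma}

\begin{proof}
Suppose $a$ has many neighbors, no two alike. A letter that distinguishes two of them can be placed at the beginning or the end of every word, and so can be regarded as an element of $K$. This preserves rigidity. Thus we obtain triples $(b,b',v)$ as above, with $v\in K-T$. Form a periodic matrix whose periods consist of the word $bab'ab$ and the element $v$.

In $B$, each letter of this word has an arc to its predecessor. By (\ref{eq:split}), there is an arc from $b$ or $b'$ to $v$, and an arc from $v$ to $b$ or $b'$. The two copies of $b$ have the same arcs to and from $v$. So some letter is on a cycle, and Lemma \ref{lem:cycle} contradicts rigidity.
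\end{proof}

\section{Long paths}\label{sec:paths}

This section concerns case (M) only, and we take $K=T$ unless we say otherwise.

\begin{theorem}\label{thm:path}
The length of an induced path in a rigid alphabet is bounded in terms of $\F$ and $k$.
\end{theorem}

We begin by describing neutral words more concretely. Since $U$ determines $U^\perp$, it is enough to consider vectors $\mu$ supported on moves. Let $\xi$ be the part of $\mu$ in $T$. Let $u$ record the sum of $\mu$ over the occurrences of each move, and put $\eta=A(T,u)$.

Give each test $x$ the initial {\it content} $f_x=P(x,u)+A(x,\xi)$, and read the word from left to right. A move $y$ subtracts a multiple of $\Gamma(\cdot,y)$ from the contents, and these multiples add up to $u$. A test requires its own current content to be zero. By (\ref{eq:period}), these are exactly the equations of the word. So the word is neutral if and only if the pairs $(\xi,\eta)$ that occur are exactly those with $\eta=0$.

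We write an induced path as $\dots x_iy_ix_{i+1}\dots$, with tests $x_i$ and moves $y_i$. After scaling letters we may assume that $\Gamma(\cdot,y_i)=\one_i-\one_{i+1}$ on its tests, where $\one_i$ is a unit vector. The path is a {\it ray} if $i\ge1$ and a {\it line} if $i\in\mathbb Z$. A {\it comb} is a path with further moves $c_i$ such that $\Gamma(\cdot,c_i)=\one_i$ and $y_i=c_i-c_{i+1}$ in all data. Each word in a comb with $n$ tests defines a linear relation between the initial contents $f\in\F^n$, called {\it inputs}, and the final contents $f'\in\F^n$, called {\it outputs}.

An {\it environment} is a subspace $E$ of $\F^n\times\F^n\times\F^k$. A relation $R$ is {\it neutral} for $E$ if
\[
\{t:(f,f',t)\in E\text{ for some }(f,f')\in R\}=\{t:(f,f,t)\in E\text{ for some }f\}.
\]
In a finite path or comb, $f-f'$ determines $u$, where in a comb we express $u$ in terms of the $c_i$. So the triples $(f,f',(\xi,\eta))$ form an environment, and the two meanings of neutrality agree. One may picture a planar grid whose horizontal paths are joined up outside the grid by arbitrary linear equations.

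\begin{lemma}\label{lem:env}
(i) If no one-letter comb word is neutral for $E$, then $E$ is the environment of a comb, up to a change of coordinates in $\F^k$.\\
\indent (ii) There is an integer $m_0$ such that every environment has a neutral relation of the following form. At most $m_0$ inputs are equated with the same number of outputs, in some order. Every other input or output is either zero or unrestricted.
\end{lemma}

\begin{proof}
(i) If $(f,f,0)\in E$ and $f_i\ne0$, then $x_i$ is neutral. If $\one_i$ is not a value of $f-f'$ on $E$, then $c_i$ is neutral. So neither happens. Choose coordinates $t=(\xi,\eta)$ in which the identity relation gives the subspace $\eta=0$. Then $u=f-f'$ and $\xi$ are coordinates on $E$. Moreover, $f$ is a linear function of $(u,\xi)$, and $\eta$ is a linear function of $u$. These functions define the comb.

(ii) Take a neutral relation of this form with as few equated pairs as possible; the identity is a candidate. Imposing its other conditions on $E$ gives an environment for the pairs. By minimality, no nonempty word in the letters $x_i,c_i$ is neutral for it. By (i), these letters form a rigid alphabet.

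Suppose there are many pairs. We can choose many indices with the same rows on $T$ such that $P(x_i,c_j)$ equals $\alpha,\beta,\gamma$ for $i<j$, $i=j$, $i>j$, respectively. By Lemma \ref{lem:cycle}, neither the periods $x_ic_i$ nor the periods $c_ix_i$ give a cycle. Hence $\{\alpha,\gamma\}=\{\beta,\beta-1\}$. Choose $i,j$ with $P(x_i,c_j)=\beta$ and $P(x_j,c_i)=\beta-1$.

Whenever $u$ is supported on $\{i,j\}$, we have $f_j=f_i'$. Replace these two pairs by the conditions $f_i=f_j'$ and $f_j=0$, leaving $f_i'$ unrestricted. Then $u_i+u_j=0$, so $\eta=0$. For each $\xi$ there is a solution with $u_i=A(x_i,\xi)$. The new relation is therefore neutral, contrary to minimality.
\end{proof}

A letter $z$ is a {\it leak} of a line if there is a letter $a$ of the line such that, on the line, the neighbors of $z$ are among those of $a$ but $\Gamma(z,\cdot)$ is not a multiple of $\Gamma(a,\cdot)$. It is a {\it move-leak} or a {\it test-leak} according to its side. Given a move-leak $c$, let $c_i$ be the combination of $c$ and the $y_j$ with $\Gamma(\cdot,c_i)=\one_i$ on the line. These combinations extend the line to a comb.

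It is convenient to describe words by {\it programs}. A program acts on a row of registers, each holding an element of $\F$, by the following operations. It can {\it insert} a register with content zero, or {\it remove} a register, which requires its content to be zero. It can {\it transfer} an arbitrary amount between neighboring registers, or {\it reset} a register to an arbitrary value. To {\it merge} two neighboring registers is to transfer and then remove one of them.

Consider the tests $x_a,\dots,x_b$ of a path, and a program that starts and ends with one register per test and never has more. If the program has no resets, then its relation is the relation of a word. To see this, keep the registers in order on some of the tests, and keep content zero on the others. A register is shifted to a vacant neighboring test by a move followed by a test. The word is nonempty if the program removes a register.

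Suppose also that $c$ is a move-leak with neighbors among $x_0,x_1$. Then we can reset a register whenever those on its left fit on $x_a,\dots,x_{-1}$ and those on its right fit on $x_2,\dots,x_b$. We shift it to $x_0$ and use the word $cy_0x_1$.

\begin{lemma}\label{lem:fork}
Suppose a line in a rigid alphabet has a move-leak. Then every test $d$ satisfies $\Gamma(d,c_i)=0$ for all but finitely many $i$. In particular, the line has no test-leak.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:degree}, $d$ has finitely many neighbors on the line. So $\Gamma(d,c_i)$ is eventually constant in each direction. A test-leak has $\sum_i\Gamma(d,y_i)\ne0$, and then the two constants differ. Thus, after reflecting and scaling, it suffices to rule out that $\Gamma(d,c_i)=1$ for all sufficiently negative $i$.

Work on $x_{-n},\dots,x_n$ with $n$ large. The quantity $\delta=f_d-\sum_i\Gamma(d,c_i)f_i$ does not change during a word. When there are at most $2m_0+2$ registers, we can reset any of them. We can also shift them all far to the left and use $d$ to require that their sum be $-\delta$.

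Now insert an extra register, reset it, and use $d$. Reset any two of the other registers and use $d$ again. Finally reset and remove the extra register. Whatever the value of $\delta$, the effect is to transfer an arbitrary amount between the two chosen registers. Hence we can permute up to $m_0$ registers at will.

Take the relation of Lemma \ref{lem:env}(ii). Remove its zero inputs and merge each run of unrestricted inputs, leaving at most $2m_0+1$ registers. Reset and remove the unrestricted ones, and permute the others. Produce the outputs by the reverse of the first steps. This gives a nonempty neutral word, a contradiction.
\end{proof}

A {\it variant} of a line is a line that differs from it in finitely many letters. Two tests are {\it parallel} if their rows in $\Gamma$ are nonzero multiples of each other.

\begin{lemma}\label{lem:tame}
Let $\Lambda$ be a line in a rigid alphabet.\\
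\indent (i) The neighbors on $\Lambda$ of any move lie among two consecutive tests.\\
\indent (ii) If no variant of $\Lambda$ has a test-leak, then every test in the component of $\Lambda$ is parallel to a test of $\Lambda$.
\end{lemma}

\begin{proof}
(i) Suppose the first and last neighbors of a move $z$ are $x_i$ and $x_j$, with $j\ge i+2$. Then $y_i$ is a move-leak of the line $\dots x_izx_j\dots$. For this line, $\Gamma(x_{i+1},c_h)\ne0$ for all $h\le i$, contrary to Lemma \ref{lem:fork}.

(ii) Let $d$ be a test. If its first and last neighbors on $\Lambda$ are $y_i$ and $y_j$ with $j\ge i+2$, then $x_{i+1}$ is a test-leak of the variant $\dots y_idy_j\dots$. So this does not happen, and $d$ itself is not a leak. Hence there are a test $x$ of $\Lambda$ and a scalar $\kappa$ such that $g=\Gamma(d,\cdot)-\kappa\Gamma(x,\cdot)$ vanishes on $\Lambda$. The same holds on every variant. In particular, the row of any test has sum zero over the scaled moves of any variant.

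We claim that $g(z)=0$ for every move $z$ with a neighbor on $\Lambda$. If $z$ has two neighbors, it can replace a move of $\Lambda$, and the claim follows by summing over this variant. If it has one neighbor, then it is a move-leak and $g(c_i)$ is a fixed nonzero multiple of $g(z)$. The claim then follows from Lemma \ref{lem:fork}.

Suppose $d$ is adjacent to such a move. Then $\kappa\ne0$, so $d$ can replace $x$ in $\Lambda$. Applying the claim to this variant, with $d$ and $x$ exchanged, shows that $g$ also vanishes on all neighbors of $d$. Thus $g=0$. Parallel tests have the same neighbors, so (ii) follows by induction on the distance to $\Lambda$.
\end{proof}

We next define limits of a rigid ray $\Pi$, which may have been extended to a comb. Fix an ultrafilter on some set. Limits and the words ``almost all $t$'' refer to this ultrafilter. A {\it germ} is a family of letters of the form $(x_{i_t})$, $(y_{i_t})$, or $(c_{i_t})$ with $i_t\to\infty$, taken up to equality for almost all $t$. Germs of the first two forms are {\it plain}. The germs form an alphabet, with
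\[
\hat P(a,b)=\lim_s\lim_tP(a_s,b_t),\qquad \hat\Gamma=\hat P+\hat P^{\mathsf T},\qquad A(a,T)=\lim_tA(a_t,T).
\]

For finitely many germs we can choose $t_1,t_2,\dots$ successively, inside any given member of the ultrafilter, so that $P(a_{t_i},b_{t_j})=\hat P(a,b)$ for $i<j$. So every word of germs has the same matrix as a word of $\Pi$ whose indices are far apart. In particular, the plain germs form a rigid alphabet. This remains true if we add the moves $y_l$ of $\Pi$ to $K$, with entries $A(a,y_l)=\lim_tP(a_t,y_l)$.

For a word $w$ of plain germs, the same choice gives a periodic matrix with periods $w_{t_1},w_{t_2},\dots$. Its digraph $B$ has no cycle, by Lemma \ref{lem:cycle}. For occurrences $a,b$ in $w$,
\begin{equation}\label{eq:B}
B(a,b)=\lim_tP(a_t,b_t)-\hat P(a,b)-\begin{cases}0&\text{if $a$ precedes $b$,}\\ \lim_t\Gamma(a_t,b_t)&\text{otherwise.}\end{cases}
\end{equation}
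Since $B+B^{\mathsf T}=-\hat\Gamma$, there is exactly one arc between $a$ and $b$ if they are adjacent germs, and there is none otherwise. A {\it track} is a sequence of germs $(x_{i_t+m})$, $(y_{i_t+m})$, where $m\in\mathbb Z$.

\begin{lemma}\label{lem:track}
Each track is a line, on which $\hat\Gamma$ agrees with $\Gamma$ up to a common sign. The arcs within a track either all point forward in the word or all point backward. The arcs between two distinct tracks all have the same direction, and these directions form no cycle.
\end{lemma}

\begin{proof}
If $a,b$ are consecutive on a track, then (\ref{eq:B}) takes two different values, which must be $0$ and $-\hat\Gamma(a,b)$. So the arc between them always points forward or always points backward, and this determines the sign. If $ab$ and $bc$ had different directions, the word $bacb$ would have a cycle. Consequently, for any $a,b$ on a track, some word has a directed path from an occurrence of $a$ to an occurrence of $b$.

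All other arcs are independent of the order of the word. Suppose some of them form a closed walk after each track is contracted to a point. Concatenating the words just found would then give a cycle in $B$. This proves the remaining statements, including that a track has no chord.
\end{proof}

\begin{lemma}\label{lem:band}
Let $\Pi$ be a rigid ray. Then for some ultrafilter, a variant of a track has a test-leak in the alphabet of plain germs.
\end{lemma}

\begin{proof}
Suppose not. We will show that the environment of $x_1,\dots,x_n$ joins the inputs and outputs in boundedly many bands. Narrowing these bands will give a neutral word.

The test $x_i$ has two {\it ends}, $(i,-)$ and $(i,+)$. Adding an integer to an end shifts its index. Define vectors in $\F^{\mathbb N}$ by
\[
r_{(i,-)}(l)=P(x_i,y_l),\qquad r_{(i,+)}(l)=P(x_i,y_l)-\Gamma(x_i,y_l).
\]
The input and output of $x_i$ are $f_\alpha=r_\alpha\cdot u+A(x_i,\xi)$, where $\alpha$ is the corresponding end.

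In a word of germs we regard a negative end as a test placed before all moves, and a positive end as a test placed after them. Thus each track has three {\it layers}: its negative ends, its moves, and its positive ends. By Lemma \ref{lem:tame}, parallelism matches the tests of any two tracks in a component by a shift or a reflection. In particular, the two tracks are joined by arcs. By Lemma \ref{lem:track}, the layers of a component can be linearly ordered so that all arcs point downward. The three layers of a track are consecutive, with the moves in the middle.

For a germ $\alpha$ of ends, let $\rho_\alpha=\lim_tr_{\alpha_t}$, taken coordinatewise. For a germ $y=(y_{l_t})$ we have
\[
\lim_t(r_{\alpha_t}-\rho_\alpha)(l_t)=-B(y,\alpha).
\]
This equals $\hat\Gamma(\alpha,y)$ if $y$ is above $\alpha$, and zero otherwise. The limit is also zero if $l_t$ is bounded. If $\hat\Gamma(\alpha,\cdot)=\kappa\hat\Gamma(\beta,\cdot)$, put $\delta_t(\alpha,\beta)=(r_{\alpha_t}-\rho_\alpha)-\kappa(r_{\beta_t}-\rho_\beta)$. We obtain the following.

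$(*)$ {\it A family $l_t$ lies in the support of $\delta_t(\alpha,\beta)$ for almost all $t$ if and only if $(y_{l_t})$ is a germ that is adjacent to $\alpha$ and lies between $\alpha$ and $\beta$.}

\medskip
\noindent{\bf Claim.} {\it There is a finite set $Q\subseteq\F^{\mathbb N}$ such that the following holds for every $n$. Work modulo the span of $Q$ and the vectors that vanish on $1,\dots,n-2$. For each end $\alpha$ of index at most $n$, either $r_\alpha\equiv0$, or
\[
r_\alpha\equiv\kappa r_\beta\quad\text{and}\quad r_{\alpha+1}\equiv\kappa'r_{\beta+\epsilon}
\]
for some nonzero $\kappa,\kappa'$, some $\epsilon=\pm1$, and some end $\beta$ whose index is at most $n$ and differs from that of $\alpha$ by at least three.}

\medskip
Suppose each $Q$ has a counterexample $(n_Q,\alpha_Q)$. Choose an ultrafilter on the finite sets $Q$ such that each fixed vector belongs to almost all of them. The index of $\alpha_Q$ then tends to infinity. We use the product ultrafilter on pairs $t=(Q',Q)$, with $\lim_t=\lim_{Q'}\lim_Q$. Put $n_t=n_Q$, $\alpha_t=\alpha_Q$, and $\alpha_t'=\alpha_{Q'}$.

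The germs $\alpha$ and $\alpha'$ are alike, they have the same vector $\rho$, and they occupy corresponding layers of distinct tracks. The track of $\alpha'$ is the lower one, because $\lim_t(r_{\alpha_t}-\rho_\alpha)(l_t)=0$ whenever $l_t$ depends only on $Q'$.

Call a coordinate $l$ {\it visible} if $l\le n_t-1$, and use the same word for germs of moves. If $\alpha$ is in the top layer of its track, let $J_t$ be the visible support of $r_{\alpha_t}-\rho_\alpha$. This set is nonempty for almost all $t$, since $\alpha_t$ is a counterexample. If $\alpha$ is in the bottom layer, let $J_t$ be the visible support of $\delta_t(\alpha,\alpha')$. This set contains the moves next to $\alpha'$. In both cases the germs in $J$ are visible neighbors of $\alpha$ on other tracks, all on one side of $\alpha$. Moreover, every visible neighbor of $\alpha$ between $\alpha$ and a germ in $J$ is again in $J$.

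For a germ $y_l$ in $J$, exactly one of $x_l,x_{l+1}$ is parallel to $\alpha$. Let $\beta(l)$ be its end nearer to $\alpha$. We want a nearest $\beta(l)$, and to find it we show that $\beta(l)$ can be computed separately for each $t$.

Each of $x_l,x_{l+1}$ is adjacent to one of the two moves $y$ next to $\alpha$ on its track. By Lemma \ref{lem:degree}, with the moves of $\Pi$ in $K$, only finitely many vectors $\rho$ occur for these tests. So finitely many coordinates identify their vectors $\rho$. These vectors determine $\hat P(y,x_l)$ and $\hat P(y,x_{l+1})$. Also, $\hat P(x_l,y)$ and $\hat P(x_{l+1},y)$ are limits of values of the fixed function $i\mapsto\lim_tP(x_i,y_t)$. Hence there is a finite coloring of $\mathbb N$ such that the color of almost all $l_t$ determines which of the two tests is parallel to $\alpha$, together with its $\kappa$ and $\rho$. The correct end is the one for which $\delta_t$ vanishes at $l_t$.

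We can therefore define sets $S_t(j)$, for all $t$ and $j\in J_t$, such that for every germ $y_l$ in $J$ the set $S_t(l_t)$ is almost always the visible support of $\delta_t(\alpha,\beta(l))$. Choose $l_t\in J_t$ to minimize $|S_t(l_t)|$. Suppose there is $l_t'\in S_t(l_t)$ for almost all $t$. Then $y_{l'}$ is in $J$ and lies on a nearer track. By $(*)$, we have $S_t(l_t')\subseteq S_t(l_t)-\{l_t'\}$ for almost all $t$, a contradiction. So no visible neighbor of $\alpha$ lies between $\alpha$ and $\beta=\beta(l)$.

The end $\alpha+1$ is parallel to $\beta+\epsilon$ for some $\epsilon=\pm1$. If a neighbor of $\alpha+1$ of index at most $n_t-2$ lay between them, its track would also contain a visible neighbor of $\alpha$. So there is none. The four vectors $\rho$ involved belong to almost all $Q$, and hence $(*)$ gives both congruences for almost all $t$. This contradiction proves the Claim.

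\medskip
Now fix $n$. The $2n$ vectors $r_\alpha$ span a space of dimension at least $n-O(1)$ in the quotient, since the differences $r_{(i,-)}-r_{(i,+)}$ do. By the Claim, each class of proportional nonzero vectors contains at least two ends. So all but $O(1)$ ends lie in classes of size exactly two, and we call two such ends {\it partners}.

Cut the sequence of inputs and the sequence of outputs between $\alpha$ and $\alpha+1$, unless these two ends have consecutive partners. By the Claim, this gives $O(1)$ intervals. Each interval is a single end with no partner, or is matched to another interval in the same or the reverse order. In each matched pair, call one interval {\it primary} and the other {\it secondary}.

Let $h\in\F^m$ list $\xi$, $\eta$, $u_{n-1}$, the values $\rho\cdot u$ for $\rho\in Q$, and the values $f_\alpha$ at the ends with no partner. Here $m=O(1)$. If $\beta$ is primary and $\alpha$ is its partner, then
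\begin{equation}\label{eq:link}
f_\alpha=\kappa_\beta f_\beta+g_\beta(h)
\end{equation}
for a linear function $g_\beta$. So $h$ and the primary values $f_\beta$ determine $u$. The possible lists of these values form a subspace of dimension at least $n-1$ in a space of dimension at most $n+m$. This subspace is defined by an equation
\begin{equation}\label{eq:hub}
\sum_\beta f_\beta a_\beta=\psi(h),
\end{equation}
where $a_\beta\in\F^{m+1}$ and $\psi$ is linear. Thus (\ref{eq:link}) and (\ref{eq:hub}) describe the environment.

Label each primary end $\beta$ by $\kappa_\beta$, $g_\beta$, $a_\beta$, and the sum of the functions $g$ over the earlier ends of its interval. There are finitely many labels. Infinitely many $n$ have the same arrangement and matching of intervals, the same $m$ and $\psi$, and the same total of the functions $g$ on each primary interval. By Higman's lemma \cite{higman}, there are two of them, $n<n'$, such that each sequence of labels for $n$ is a subsequence of the corresponding sequence for $n'$.

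For $n'$, call the primary ends outside these subsequences, and their partners, {\it spare}. The labels ensure that the functions $g$ have sum zero on each maximal run of spare ends in a primary interval. Consider the following program. It removes each spare primary input. It merges each maximal run of spare inputs in a secondary interval and removes the result. It then creates the spare outputs by the reverse operations.

This program sets $f_\beta=0$ at the spare primary ends. It also requires sum zero on each spare secondary run, which then follows from (\ref{eq:link}). Finally, it equates the remaining $n$ inputs with the remaining $n$ outputs in order. What is left is exactly the set of equations of the empty word for $n$. So the program is neutral, contrary to the rigidity of $\Pi$.
\end{proof}

\begin{lemma}\label{lem:comb}
(i) If a rigid ray is extended to a comb, then the comb has neutral words with arbitrarily many tests in which the indices of the letters differ pairwise by at least two.\\
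\indent (ii) There is an integer $n_0$ such that every environment with $n_0$ inputs has a nonempty neutral comb word.
\end{lemma}

\begin{proof}
(i) Suppose not. A test can be repeated by (\ref{eq:aba}), so no neutral word of germs contains a test. By (\ref{eq:aba}) again, the component of any track is rigid, even when the germs that are not plain are included.

Let $\Lambda$ be a variant of the track of $(x_{i_t})$, and put $\hat c_m=(c_{i_t+m})$. For large $m$, the difference $\hat c_m-\hat c_{m+1}$ is a move of $\Lambda$. So on the tests of $\Lambda$ we have $\hat\Gamma(\cdot,\hat c_m)=\pm\one_m+\zeta$ for all large $m$, where $\zeta$ does not depend on $m$. By Lemma \ref{lem:tame}(i), each of these vectors is supported on two consecutive tests, which forces $\zeta=0$. Thus $\hat c_m$ is a move-leak of $\Lambda$. By Lemma \ref{lem:fork}, $\Lambda$ has no test-leak. This contradicts Lemma \ref{lem:band}.

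(ii) Otherwise Lemma \ref{lem:env}(i) gives rigid combs of every length. By K\"onig's lemma there is an infinite one, contrary to (i).
\end{proof}

\begin{lemma}\label{lem:noleak}
No line in a rigid alphabet has a leak.
\end{lemma}

\begin{proof}
By duality we may assume that there is a move-leak with neighbors among $x_0,x_1$. Apply Lemma \ref{lem:comb}(i) to the ray $x_1y_1x_2\dots$ and the combinations $c_i$. We get a neutral word $w$ with at least $n_0+1$ tests, whose letters act on disjoint registers among $x_1,\dots,x_n$ for some $n$. The difficulty is that its resets may be far from the leak.

Work on $x_{-n},\dots,x_n$, and call the registers that start at negative indices {\it left} registers. Write $w$ as a program that first removes the tested registers and reinserts them at the very end. In between, the last $n_0$ left registers can always be reset, because each has at most $n-1$ registers on either side.

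Choose a moment in between. The alphabet and the rest of the program form an environment for the last $n_0$ left registers. By Lemma \ref{lem:comb}(ii), we can insert a nonempty word on these registers without losing neutrality. Each letter can be written as a program that has one register fewer at some moment. For $x_i$ we remove and insert; for $y_i$ we merge, insert, and transfer; for $c_i$ we reset, remove, insert, and reset. At such a moment we repeat the construction.

Eventually there is a moment with only $n_0-1$ left registers, and hence with at most $n-1$ registers in all. At this moment every register can be reset. The transfers and resets of $w$ commute with all operations on left registers, so we may perform them at this moment. The resulting program is realized by a nonempty neutral word, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
If there are arbitrarily long rigid paths, then K\"onig's lemma gives a rigid ray. Its plain germs form a rigid alphabet, so Lemmas \ref{lem:band} and \ref{lem:noleak} contradict each other.
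\end{proof}

\section{A proof of Theorem \ref{thm:flex}}

We prove both parts in the following form: {\it there is an integer $\ell$ such that, in a positive instance, every well-linked set of $\ell$ elements of $V-T$ contains a flexible element.}

Suppose not. Then there are positive instances, all of one kind, with arbitrarily large well-linked sets $W$ of inflexible elements. For each element of $W$, fix a {\it forbidden} state, in which its removal loses $L_0$.

Call a template with a marked element $e\in Z$ {\it persistent} if, for every number of periods, its matrix represents a minor of one of these instances in the following way: $A[T]$ represents $L_0$, and the copies of $e$ are elements of $W$ whose on states are forbidden. No neutral set then contains a copy of $e$. By Lemma \ref{lem:cycle}, $e$ is on no cycle of $B$.

In case (G) we can change the diagonal entries of unmarked elements. So we always assume that $B$ has zero diagonal, and regard the template as an alphabet. Let $\Omega$ be the component of $e$ in this alphabet. It is rigid by (\ref{eq:aba}). The {\it rank} of the template is the rank of $A[\Omega,K]$. We may form new persistent templates by using words as periods, by grouping periods, and by Lemma \ref{lem:cycle}(iii), provided that a marked copy of $e$ is kept.

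\begin{lemma}\label{lem:rank}
The ranks of persistent templates have a finite maximum $r$, and $r\ge2$.
\end{lemma}

\begin{proof}
We first bound the length of an induced path $a_0a_1\dots a_{n+1}$ in $\Omega$. In case (M) this is Theorem \ref{thm:path}. In case (G), take a period that lists all letters of $\Omega$ and then continues with $a_1\bar a_1a_2\bar a_2\dots a_n\bar a_n$. Here $\bar a_i$ is a copy of $a_i$ with its diagonal entry changed. For $S=\{\bar a_1,\dots,\bar a_n\}$, the matrix $B[S]$ is unitriangular. Lemma \ref{lem:cycle}(iii) leaves the initial letters unchanged and turns the later copy of $a_j$ into $a_1+\dots+a_j$. These $n$ letters are adjacent to $a_0$, and no two are alike. So $n<\Delta$ by Lemma \ref{lem:degree}.

Thus the classes of alike letters of $\Omega$ form a connected graph of bounded degree with no long induced path. Their number, and hence the rank, is bounded.

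For the lower bound, take a representation of $L$ that extends one of $L_0$. Since the off states are not forbidden, we may assume that the on states are forbidden throughout $W$. Any two elements $b,b'$ of $W$ have $\lambda(\{b,b'\})=2$, so a third element distinguishes them. By (\ref{eq:split}) we get a persistent template with $B(e,v)\ne0$ for some $v$, where $e$ is $b$ or $b'$. Since $e$ is on no cycle, $B(v,e)=0$, and so $\Gamma[\{e,v\}]$ is nonsingular. When this template is made full, its rank is at least two.
\end{proof}

\begin{lemma}\label{lem:reach}
In a persistent template of rank $r$, let $z$ be reachable from $\Omega$ in $B$. Then $A(z,K)$ is in the row space of $A[\Omega,K]$.
\end{lemma}

\begin{proof}
Among all counterexamples, choose one with a directed path $z_0z_1\dots z_h$ from $\Omega$ to $z$ that is as short as possible. Only $z_0$ is in $\Omega$, so $\Gamma(\Omega,z_i)=0$ for $i\ge1$. Hence $B(z_1,z_0)=-B(z_0,z_1)\ne0$. Let $b\in\Omega$ be adjacent to $z_0$.

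Group the periods in threes, and apply Lemma \ref{lem:cycle}(iii) to the copy of $\{z_0,z_1\}$ in the second period. The copy of $\Omega$ in the first period is unchanged, and we mark its $e$. The copy of $b$ in the third period becomes $b'=b+\kappa z_1$ with $\kappa\ne0$. It is still adjacent to the first copy of $z_0$. By the maximality of $r$, the row space has not grown, so it contains $A(z_1,K)$. In particular, $h\ge2$.

Consider the copies of $z_2,\dots,z_h$ in the second period. The new entry of $B$ from $b$ to $z_2$ is $\kappa B(z_1,z_2)\ne0$. The arcs $z_i\to z_{i+1}$ with $i\ge2$ survive, because $z_0$ and $z_1$ have no arcs to $z_{i+1}$. The row of $z_h$ on $K$ has changed only by a combination of the rows of $z_0$ and $z_1$. So $bz_2\dots z_h$ gives a shorter counterexample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Take a full persistent template of rank $r$. Let $w$ be a word starting with $e$ such that $we$ is a closed walk through all of $\Omega$. A high power of $w$, together with $K$, gives a matrix $A[Y]$ that represents a minor of one of our systems $L$. In this word choose many intervals $I_j$ that spell $w^re$. Extend each by $|w|$ letters on either side to an interval $I_j^+$, keeping the $I_j^+$ disjoint. Both $I_j$ and $Y-I_j$ contain more than $r$ elements of $W$. Therefore
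\begin{equation}\label{eq:linked}
\lambda(X)>r\quad\text{whenever $X\cap Y=I_j$ for some $j$.}
\end{equation}

Pass to a minimal minor of $L$ that satisfies (\ref{eq:linked}) and has the system of $A[Y]$ as a minor. Extend $A[Y]$ to a representation $A$ of it. We claim that no element $v\notin Y$ has two states that both keep the minor on $Y$. Otherwise the two removals would violate (\ref{eq:linked}) with sets $X$ and $X'$, meeting $Y$ in $I_j$ and $I_{j'}$. If $j=j'$, apply Lemma \ref{lem:std}(iii) to $X$ and $X'$. If $j\ne j'$, apply it to $X$ and the complement of $X'$. In both cases we get $2r\ge2(r+1)-1$, which proves the claim.

Fix $j$. Since the template is full, $A[I_j,Y-I_j]$ and $A[I_j,K]$ both have rank $r$. Define $D$ as in (\ref{eq:D}), using a nonsingular $r\times r$ submatrix of $A[I_j,K]$. By (\ref{eq:D}) and (\ref{eq:linked}), $D$ has a path $v_0v_1\dots v_h$ from $I_j$ to $Y-I_j$. Choose a shortest one.

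We next show that $h$ is bounded in terms of $r$ and $\F$. For $2\le i\le h-2$ we have $D(I_j,v_i)=0$ and $D(v_i,Y-I_j)=0$. So these elements have at most $|\F|^{2r}$ different rows on $Y$. If $h$ is very large, there are many separated subpaths of $|\F|^{2r}+2$ such elements that have the same internal matrix and the same rows on $Y$. The entries of $A-D$ depend only on rows on $Y$, and $D$ has no arc from an earlier subpath to a later one. Hence the subpaths are the periods of a periodic matrix, with $Y$ in the role of $K$ and with $B=D$.

In one subpath, choose $v_{i-1},v_i,v_{i'}$ with $i<i'$ such that $v_i$ and $v_{i'}$ have the same row on $Y$. If $\Gamma(v_{i-1},v_i)=0$, then $v_i\to v_{i-1}$. Otherwise $\Gamma(v_{i-1},v_{i'})\ne0$, and then $v_{i'}\to v_{i-1}$. In both cases $B$ has a cycle. Lemma \ref{lem:cycle} now gives a nonempty set that can be removed in the on state without changing $A[Y]$. This contradicts the claim, so $h$ is bounded.

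Let $Z_j=K\cup I_j^+\cup\{v_1,\dots,v_h\}$. Its size is bounded independently of the number of intervals. By (\ref{eq:D}),
\begin{equation}\label{eq:witness}
\rk A[X,Z_j-X]>r\quad\text{whenever $X\subseteq Z_j$ and $X\cap Y=I_j$.}
\end{equation}
Apply Ramsey's theorem to the sets $Z_j$, in the order of the word, and make the resulting template full. Only finitely many templates can arise, so we obtain a persistent one. It has a fixed part $K'\supseteq K$ and a period $Z\supseteq I^+$, where we now drop the subscript $j$. Each letter of $I^+$ has an arc in $B$ to its predecessor. The first and last elements $e_1,e_2$ of $I$ are copies of $e$, so neither is on a cycle. With $e_2$ marked, the template has rank $r$.

Let $X$ consist of the elements of $Z$ on directed walks from $e_2$ to $e_1$. Then $X\cap I^+=I$. By Lemma \ref{lem:reach}, $A[X,K']$ has rank $r$, so its columns are spanned by those of $A[X,K]$. If $z\in Z-X$, then $B(X,z)=0$ or $B(z,X)=0$. So on $X$ the column of $z$ is a column of $P$ or of $-P^{\mathsf T}$, and hence of $A[X,K']$. Thus all columns of $A[X,Z_j-X]$ are spanned by those of $A[X,K]$.

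By (\ref{eq:witness}), $X$ must therefore contain an element of $Y$ outside $I^+$. This element is an occurrence of some letter $a$, and it has the same row on $K$ as an occurrence of $a$ in $I$. So the two occurrences have the same row on all of $Z_j-X$. However, some neighbor of $a$ occurs between them in $I^+-I$, and it distinguishes them. This contradiction proves the theorem.
\end{proof}

\section{A proof of Theorem \ref{thm:main}}

Theorem \ref{thm:flex} does not say which element of a well-linked set is flexible. We will arrange matters so that fewer than $\ell$ inflexible elements are ever met, and then try all possibilities for them.

Fix $L_0$, and let $\ell$ be as in the previous section. A {\it cut} is a set $X$ with $\lambda(X)\le\ell$. A set {\it splits} $Y$ if it contains some but not all of $Y$.

\begin{lemma}\label{lem:cuts}
The following tasks can be carried out, or found impossible, in polynomial time.\\
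\indent (i) Given $F\subseteq V$ and $a\le|F|/3$, find a cut with at least $a$ elements of $F$ on each side.\\
\indent (ii) Given $F,Z\subseteq V$ and $j\le\ell$, minimize $|X\cap F|$ subject to $X\supseteq Z$ and $\lambda(X)\le j$.\\
\indent (iii) Partition a given cut into two sets with smaller values of $\lambda$, without splitting any member of a given family.
\end{lemma}

\begin{proof}
Try all choices of a maximal nonsingular submatrix $A[I,J]$ of $A[X,V-X]$. By (\ref{eq:D}), the corresponding sets $X$ are those that contain $I$, avoid $J$, and have no outgoing arc in $D$. There is a smallest such set containing $Z$, if there is any, and this gives (ii).

For (i), scan a maximal chain of these sets. If the chain jumps over the allowed range, then one strong component of $D$ has at least $a$ elements of $F$. It is then enough to test the smallest set containing this component and the largest set avoiding it. For (iii), choose the submatrices for both parts. The remaining conditions form an instance of 2-SAT.
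\end{proof}

\begin{lemma}\label{lem:compress}
There is a constant $C$ with the following property. Let $X\subseteq V-T$ and $\lambda(X)\le\ell+k$. By solving at most $C$ instances, each with at most $|X|+C$ elements, we can replace $X$ by at most $C$ elements without changing the answer. The value of $\lambda$ does not increase on any set that does not split $X$.
\end{lemma}

\begin{proof}
Write $A[X,V-X]=QQ'$, where $Q$ has $\lambda(X)$ columns. In case (M), choose the factorization to respect the two sides. Call $(A[X],Q)$ the {\it piece}, and call the remaining data, including $Q'$, the {\it context}. Any piece can be combined with any context of the same shape.

A choice of states on $X$ affects the rest of the system only through the subspace of pairs $(z,Q^{\mathsf T}\mu)$ for which $(\mu,A[X]\mu+Qz)$ lies in the chosen states. There are finitely many such subspaces. So there are finitely many classes of pieces, where equivalent pieces give the same answer in every context. Fix a representative of each class and finitely many contexts that distinguish the classes. Use these contexts to identify the class of the piece, and substitute its representative. The last statement holds because the new rows on $V-X$ lie in the row space of $Q'$, which is that of $A[X,V-X]$.
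\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the size of $N$ or $H$. There are polynomially many choices of $T$ and finitely many choices of a system $L_0$ on $T$ that gives a copy of $N$ or $H$. So it is enough to decide whether an instance is positive. Let $n=|V|$ and $s=\lceil n^{2/3}\rceil$. Instances with $n$ below a constant are solved directly.

If there is a cut $X$ with $s\le|X|\le n/2$, we compress $X-T$ by Lemma \ref{lem:compress} and recurse. Suppose from now on that there is no such cut. We perform a branching search that maintains a minor of $L$, a set $F$ of {\it free} elements, and a set $Z$ of fewer than $\ell$ {\it marked} elements. Initially $F=V$ and $Z=\emptyset$. The {\it weight} of a set is its number of free elements, and a set is {\it light} if its weight is less than $2s$. We maintain two conditions in the current minor.

(a) Every cut is light or has a light complement.

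(b) If $\lambda(X)<|X\cap Z|$, then $X$ has a light complement.

The search stops when $|F|<10s$. Until then, whenever a cut has weight at least $s$ on both sides, we record its light side and take the elements of that side out of $F$. This preserves (a) and (b). So suppose that every light cut has weight less than $s$.

Consider the light sets $X$ with $\lambda(X)\le|X\cap Z|$. Each has weight less than $s$, so the union of two of them is light. By submodularity, and by (b) applied to their intersection, this union satisfies the same inequality. Hence the union of all of them has weight less than $s$. By (a), any $e\in F-Z-T$ outside this union can be added to $Z$ without violating (b). We find an element $e\in F-Z-T$ for which $Z\cup\{e\}$ satisfies (b), using Lemma \ref{lem:cuts}(ii).

Removing $e$ in any state preserves (b), by Lemma \ref{lem:std}(ii). We claim that some state also preserves (a). Otherwise two different removals have cuts $X$ and $X'$, each with weight at least $2s$ on both sides. After complementing $X'$ if necessary, both $X\cap X'$ and the complement of $X\cup X'$ have weight at least $s$. By Lemma \ref{lem:std}(iii), one of them is a cut before the removal. This cut has weight at least $s$ on both sides, a contradiction.

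The search now branches. In one branch we remove $e$ in a state that preserves (a). In the other, which is allowed only if $|Z|+1<\ell$, we mark $e$. There are $O(n^\ell)$ complete runs.

The instance is positive if and only if the final minor of some run is positive. Indeed, suppose it is positive, and follow the run that removes $e$ when it is flexible and marks it otherwise. Marked elements remain inflexible in later positive minors. Moreover, $Z\cup\{e\}$ is well-linked, by (b) and because $|F|\ge10s$. So if $e$ is inflexible, the previous section gives $|Z|+1<\ell$, and the marking is allowed.

It remains to solve a final minor. Let $X_1,\dots,X_m$ be the recorded sets, restricted to its ground set. They are still cuts, and $m\le n/s$. Each has fewer than $2s$ elements outside the earlier ones, and fewer than $10s$ elements are outside all of them. We replace these sets by a laminar family of cuts, called {\it clusters}. Each cluster will have no partition into two sets of smaller $\lambda$ that splits no earlier cluster.

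For $i=1,\dots,m$, start with $X=X_i$ and go through the existing clusters $Y$ in their order of creation. If $X$ splits $Y$, then one of $\lambda(Y\cap X)$ and $\lambda(Y-X)$ is at least $\lambda(Y)$. By submodularity and symmetry, $X\cup Y$ or $X-Y$ is a cut, and we replace $X$ by it. At the end $X$ splits no cluster. Then apply Lemma \ref{lem:cuts}(iii) to $X$ and to its parts for as long as possible. This gives at most $2^\ell$ parts, which are the new clusters.

Finally, compress $Y-T$ for each cluster $Y$ in order of creation, and solve the instance that remains. All instances solved here have $O(s+m)=O(n^{2/3})$ elements. Thus, for a constant $c$, the running time satisfies
\[
t(n)\le n^c+\max\Big\{\,n^c\,t(cn^{2/3}),\ \max_{s\le x\le n/2}\big(c\,t(x+c)+t(n-x+c)\big)\Big\}.
\]
For large $n$ we have $n^d-(n-x+c)^d\ge(x-c)n^{d-1}$ and $c(x+c)^d\le c(x+c)(2n/3)^{d-1}$. It follows by induction that $t(n)=O(n^d)$ for a sufficiently large constant $d$.
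\end{proof}

\end{document}
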